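\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\pt{\partial_t}
\newcommand\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{prpstn}[thrm]{Proposition}

\begin{document}
\title{\bf Control and Stabilization of the Energy-Critical Schr\"odinger
Equation on a Periodic Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing quintic Schr\"odinger equation on $\T^3$, which is
critical in the energy space, with a control acting in an open set $\omega$.
Earlier large data stabilization results on $\T^3$ concern the cubic equation
and require the geometric control condition. We prove that a natural feedback
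drives \emph{every} finite energy solution of the \emph{critical} equation to
zero exponentially, and deduce global exact controllability in large time. Our
hypothesis on $\omega$ is \emph{weaker than geometric control}: one thin slab,
or two thin non-parallel tubes, will do. For an \emph{arbitrary} nonempty open
set, the same conclusions hold for states of large energy and small mass. The
proof rests on propagation of compactness and of regularity, following the
scheme used by Laurent, Rosier and Zhang for the Korteweg-de Vries equation.
\end{abstract}

\section{Introduction}

Nonlinear Schr\"odinger equations describe modulated waves in optics, in
plasmas and in Bose gases. In three space dimensions, the defocusing quintic
equation
\begin{equation}\label{nls}
i\pt u+\Delta u=|u|^4u
\end{equation}
has a special place among them, because its scaling preserves the Hamiltonian.
Solutions of a given energy may therefore concentrate at arbitrarily small
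scales, and the nonlinearity is not a compact perturbation of the linear flow.
Global well-posedness on $\R^3$ was proved by Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT}.

Our spatial domain is $\T^3=(\R/2\pi\Z)^3$, with Lebesgue measure normalized to
have total mass one. We write $D=(1-\Delta)^{1/2}$ and
$\|u\|_s=\|D^su\|_{L^2}$. The mass and the Hamiltonian are conserved by
\eqref{nls}, and hence so is
\[
E(u)=\frac12\|u\|_1^2+\frac16\int_{\T^3}|u|^6\,dx ,
\]
which we call the energy. The Cauchy problem was solved by Herr, Tataru and
Tzvetkov \cite{HTT} for small data, and by Ionescu and Pausader
\cite[Theorems 1.1 and 6.1, Propositions 3.3 and 3.4]{IP} in general:

\medskip
\emph{For every $u_0\in H^1(\T^3)$, equation \eqref{nls} has a global solution
with $u(0)=u_0$ in the critical space $X^1$ of \cite{HTT}. For every $R>0$, the
solutions with $E(u_0)\le R$ form a bounded subset of $X^1([0,1])$.}

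\medskip
Below, a solution on a compact interval $I$ is a function in
\[
S(I)=C(I;H^1(\T^3))\cap L^4(I;C(\T^3))
\]
which satisfies Duhamel's formula. We shall see that this class contains
$X^1(I)$ and that uniqueness holds in it.

Fix a real function $a\in C^\infty(\T^3)$ such that $\omega=\{a\ne0\}$ is
nonempty, and consider
\begin{equation}\label{forced}
i\pt u+\Delta u-|u|^4u=f,
\end{equation}
where the input $f$ vanishes outside $\omega$. We are interested in two problems.

\medskip\noindent
{\bf Stabilization problem:} \emph{Find $f$, as a function of the current
state, so that all solutions of \eqref{forced} tend to zero in $H^1$.}

\medskip\noindent
{\bf Exact control problem:} \emph{Find $f$ so that the solution of
\eqref{forced} joins two prescribed states of $H^1$.}

\medskip
Small data results for subcritical equations on tori are due to Rosier and
Zhang \cite{RZ}. For large data, Dehman, G\'erard and Lebeau \cite{DGL} treated
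compact surfaces, and Laurent \cite{L10} treated the cubic equation on some
three-manifolds, including $\T^3$. Both works assume a unique continuation
property and the \emph{geometric control condition} (GCC), which says that every
geodesic meets $\omega$. See also \cite{LBM} for a different damping. Loyola
\cite{Loy} recently showed that the first assumption can be dropped. On $\T^3$,
the outcome of \cite{L10,Loy} is as follows, solutions being taken in a
Bourgain space.

\bigskip\noindent
{\bf Theorem A:} {\em Assume the GCC and let $R>0$. There are $C,\gamma>0$ such
that the solutions of
\[
i\pt u+\Delta u-u-|u|^2u=aD^{-2}(a\,\pt u)
\]
with $\|u(0)\|_1\le R$ satisfy $\|u(t)\|_1\le Ce^{-\gamma t}\|u(0)\|_1$ for
$t\ge0$. The cubic equation is exactly controllable in large time on bounded
subsets of $H^1$.}

\bigskip\noindent
{\bf Theorem B:} {\em Assume the GCC. If a finite energy solution of
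$i\pt u+\Delta u=u+|u|^2u$ satisfies $\pt u=0$ in $\omega\times(0,T)$, then
$u=0$.}

\bigskip
The proofs use the subcritical nature of the nonlinearity, and they transport
information along every geodesic. Yet \eqref{nls} is globally well posed, and
the linear equation is controllable from any open subset of a torus. This
leaves three questions.

\medskip\noindent
{\bf Question 1:} \emph{Does Theorem A persist at the critical exponent, for
data of any size?}

\medskip\noindent
{\bf Question 2:} \emph{Does Theorem B persist at the critical exponent?}

\medskip\noindent
{\bf Question 3:} \emph{Can large solutions on $\T^3$ be stabilized from a
region that misses some geodesics?}

\medskip
We answer all three affirmatively. Call \emph{plane} a set of the form
$\{x\in\T^3:\ m\cdot x\equiv c \bmod 2\pi\}$, with $m\in\Z^3\setminus\{0\}$ and
$c\in\R$. Our geometric hypothesis is
\begin{equation}\tag{H}
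\text{for every $\nu\in\Z^3\setminus\{0\}$, the set $\omega+\R\nu$ contains a plane.}
\end{equation}
It holds in each of the following cases.
\begin{itemize}
\item $\omega$ satisfies the GCC. Then $\omega+\R\nu=\T^3$.
\item $\omega$ contains one plane, for instance $\omega=\{|x_1|<\eps\}$.
\item $\omega$ contains two non-parallel closed geodesics. Indeed, one of them
is not parallel to $\nu$, and its translates along $\R\nu$ sweep out a plane.
\end{itemize}
To define the feedback, set
\[
F(u)=|u|^4u,\qquad E'(u)=D^2u+F(u),\qquad G=aD^{-1},\qquad G^*=D^{-1}a,
\]
and $K(u)=GG^*E'(u)$. This is an explicit variant of the damping of \cite{DGL}.
The closed-loop system is
\begin{equation}\label{closed0}
i\pt u+\Delta u-|u|^4u=-iK(u),\qquad u(0)=u_0 .
\end{equation}

\begin{thrm}\label{main1}
Assume {\rm(H)}. For every $u_0\in H^1(\T^3)$, system \eqref{closed0} has a
unique global solution. There is $\kappa>0$, and for every $R>0$ a constant
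$C_R$, such that $\|u_0\|_1\le R$ implies
\begin{equation}\label{decay}
\|u(t)\|_1\le C_Re^{-\kappa t}\|u_0\|_1\qquad\text{for all }t\ge0 .
\end{equation}
\end{thrm}

Together with a local result near zero and time reversal, this gives exact
controllability.

\begin{thrm}\label{main2}
Assume {\rm(H)} and let $R>0$. There is $T>0$ such that, whenever
$\|u_0\|_1\le R$ and $\|u_1\|_1\le R$, some $f\in L^\infty(0,T;H^1)$ vanishing
outside $\omega$ produces a solution $u\in S([0,T])$ of \eqref{forced} with
$u(0)=u_0$ and $u(T)=u_1$.
\end{thrm}

The next result answers Question 2. A slightly stronger form is
Corollary \ref{ucp}.

\begin{thrm}\label{main3}
Assume {\rm(H)} and let $T>0$. A solution $u\in S([0,T])$ of \eqref{nls} which
vanishes in $\omega\times(0,T)$ is identically zero.
\end{thrm}

The loss of compactness at the critical exponent is caused by concentrated
states, which have large energy and small mass. For these no geometric
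hypothesis is needed.

\begin{thrm}\label{main4}
Let $\omega$ be any nonempty open set. System \eqref{closed0} is globally well
posed, and for every $R>0$ there is $\delta>0$ such that the conclusions of
Theorems \ref{main1} and \ref{main2} hold for the states which satisfy, in
addition, $\|u_0\|_0\le\delta$ and $\|u_1\|_0\le\delta$.
\end{thrm}

\begin{rmrk}\rm\quad
\begin{itemize}
\item[(i)] To our knowledge, Theorem \ref{main1} is the first large data
stabilization theorem with localized damping for an energy-critical
Schr\"odinger equation on a compact manifold. We know of no earlier one on
$\T^3$ without the GCC, even for the cubic equation.
\item[(ii)] A small ball does not satisfy (H), and we do not decide whether
Theorem \ref{main1} holds for it. Remark \ref{equiv} reduces this to a
uniqueness question.
\item[(iii)] The rate $\kappa$ depends only on $a$. We give no quantitative
bound on $C_R$ or on the control time.
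\end{itemize}
\end{rmrk}

We follow the scheme by which Laurent, Rosier and Zhang \cite{LRZ} stabilized
the periodic KdV equation, and which goes back to \cite{DLZ,DGL}. Decay is
reduced to an observability inequality, proved by contradiction. Propagation of
regularity and unique continuation show that the weak limit of a contradicting
sequence is zero, and propagation of compactness shows that the convergence is
strong. In our setting both propagation steps need new arguments.

For compactness, the one-dimensional commutator argument of \cite{LRZ} still
controls all frequencies except those near finitely many linear planes. These
are too few to form a concentrating bubble. A refined Strichartz estimate then
makes the critical nonlinearity disappear, without any profile decomposition.

For regularity, we observe the linearized equation, whose potential $|u|^4$ is
time-dependent and only in $L^1_tL^\infty_x$. High frequencies feel only the
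averages of this potential along closed geodesics. The averages turn out to lie
in $L^2_tL^\infty_x$, and this suffices for a Carleman estimate from a slab.
The resulting inequality makes the solution analytic in time.

Several ingredients are borrowed. The route from observability to unique
continuation through analyticity in time is that of Laurent and Loyola
\cite{LL,Loy}, after Hale and Raugel \cite{HR}; we replace their Galerkin
argument by majorants. Its last step is an elementary substitute for the
uniqueness theorems of \cite{Tat,RoZ}. Averaged potentials appear in
\cite{AM,BZw}. Frequency clusters are due to Granville and Spencer (see
\cite{B98}), and Burq and Zhu \cite{BZ} used them for observability with
time-independent potentials. Carleman weights depending on one space variable
appear in \cite{MOR,L10}. The $L^4_tL^\infty_x$ estimate and its proof are
modelled on \cite{CKSTT}.

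It is convenient to replace $u$ by $e^{-it}u$. As
$K(e^{i\theta}u)=e^{i\theta}K(u)$, equation \eqref{forced} becomes
\begin{equation}\label{open}
\pt u+iE'(u)=h,\qquad h=-ie^{-it}f,
\end{equation}
and \eqref{closed0} becomes \eqref{open} with $h=-K(u)$. We work with this form
from now on, and set $W(t)=e^{-itD^2}$.

\medskip
The remaining sections are arranged in the following way.

\smallskip
- Section 2 proves the linear observability estimates.

\smallskip
- Section 3 contains the Strichartz estimates, the propagation results and
unique continuation.

\smallskip
- Section 4 treats well-posedness and decay for the closed-loop system.

\smallskip
- Section 5 derives exact controllability.

\medskip
We close the introduction with some related work on critical equations. For the
quintic Klein-Gordon equation on a compact three-manifold, Laurent \cite{L11}
obtained exponential decay of solutions that are bounded in energy and small in
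a lower norm, under a condition slightly stronger than the GCC. Theorem
\ref{main4} is a Schr\"odinger counterpart for arbitrary open sets. For the
quintic Schr\"odinger equation, local stabilization on $\R^3$ is studied in
\cite{BCCF} by profile decomposition, and local controllability in exterior
domains in \cite{CRZ}.

\section{Linear Systems}

We write $f=\sum_k\hat f(k)e^{ik\cdot x}$ and $[f]=\hat f(0)$. The symbol
$(\cdot,\cdot)$ denotes the $L^2$ product and its extension by duality. Norms
such as $L^pH^s$ and $L^pL^q$ refer to the time interval under consideration.
We start from a classical result, which needs no hypothesis on $\omega$.

\begin{thrm}{\rm(\cite{Jaf,Kom}; see also \cite{AM})}\label{jaffard}
For every $T>0$ there is $C>0$ such that
$\|\phi\|_0^2\le C\int_0^T\|aW(t)\phi\|_0^2\,dt$ for all $\phi\in L^2(\T^3)$.
\end{thrm}

\begin{crllr}\label{freeobs}
For every $T>0$ there is $C>0$ such that
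\[
\|\psi\|_{-1}^2\le C\int_0^T\|G^*W(t)\psi\|_0^2\,dt\qquad
\text{for all }\psi\in H^{-1}(\T^3).
\]
\end{crllr}

\begin{proof}
Apply Theorem \ref{jaffard} to $D^{-1}\psi$. Since $[a,D^{-1}]$ has order $-2$,
this gives the inequality with the extra term $C\|\psi\|_{-2}^2$ on the right.
If that term could not be removed, Rellich's theorem would provide $\psi\ne0$
with $aW(t)\psi=0$ on $(0,T)$. For $\zeta\in C_0^\infty(0,T/2)$, the function
$\phi=\int\zeta(s)W(s)\psi\,ds$ is smooth and $aW(t)\phi=0$ on $(0,T/2)$. So
$\phi=0$ for every $\zeta$, which forces $\psi=0$.
\end{proof}

We next isolate the frequencies that remain observable in the presence of a
bounded source term. Let $\theta\in C^\infty(\T^3)$ be real and not identically
zero. Choose a finite set $\mathcal J\subset\Z^3\setminus\{0\}$, contained in
the support of $\widehat{\theta^2}$, such that
\begin{equation}\label{J}
\sum_{k\notin\mathcal J\cup\{0\}}|\widehat{\theta^2}(k)|\le\tfrac12[\theta^2].
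\end{equation}
Let $\zeta(s)=\min(1,\max(0,|s|-1))$, and let $Q_\gamma$ be the Fourier
multiplier with symbol
\[
q_\gamma(l)=\prod_{k\in\mathcal J}\zeta(k\cdot l/\gamma).
\]
Thus $q_\gamma(l)=1$ unless $|k\cdot l|<2\gamma$ for some $k\in\mathcal J$.

\begin{lmm}\label{nonres}
Let $T>0$. There is $C>0$ such that, for all large $\gamma$ and all
$v\in C([0,T];L^2)$ with $i\pt v+\Delta v=g\in L^1L^2$,
\[
\int_0^T\|Q_\gamma v\|_0^2\,dt\le C\int_0^T\|\theta v\|_0^2\,dt
+\frac C\gamma\big(\|v\|_{L^\infty L^2}+\|g\|_{L^1L^2}\big)^2 .
\]
\end{lmm}

\begin{proof}
Let $w=Q_\gamma v$. By \eqref{J},
\[
\tfrac12[\theta^2]\int_0^T\|w\|_0^2\,dt\le\int_0^T\|\theta w\|_0^2\,dt
+\sum_{k\in\mathcal J}|\widehat{\theta^2}(k)|\,
\Big|\int_0^T(e^{ik\cdot x}w,w)\,dt\Big| .
\]
Since $|q_\gamma(l+k)-q_\gamma(l)|\le C|k|/\gamma$, the commutator
$[\theta,Q_\gamma]$ has norm at most $C/\gamma$ on $L^2$. Hence
$\|\theta w\|_0\le\|\theta v\|_0+C\gamma^{-1}\|v\|_0$. Next, with
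$c_l(t)=e^{it|l|^2}\hat v(t,l)$,
\[
(e^{ik\cdot x}w,w)=\sum_lq_\gamma(l)q_\gamma(l+k)\,c_l\,\overline{c_{l+k}}\,
e^{it(2k\cdot l+|k|^2)} .
\]
If $k\in\mathcal J$, $\gamma\ge|k|^2$ and $q_\gamma(l)\ne0$, then
$|2k\cdot l+|k|^2|\ge\gamma$. Integrate by parts in $t$, and use the
Cauchy-Schwarz inequality with $\|c\|_{\ell^2}=\|v\|_0$ and
$\|\dot c\|_{\ell^2}=\|g\|_0$.
\end{proof}

A \emph{slab} is a set
$\Sigma=\{x:\ \mathrm{dist}(m\cdot x-c,2\pi\Z)<\eta\}$, with
$m\in\Z^3\setminus\{0\}$, $c\in\R$ and $0<\eta<1$. What matters in the next
statement is that the constant depends on $V$ only through $B$.

\begin{prpstn}\label{slab}
Let $\Sigma$ be a slab and $T,B>0$. There is $C>0$ such that
\[
\|v(0)\|_0^2\le C\int_0^T\!\!\int_\Sigma|v|^2\,dx\,dt
\]
for every real $V\in C^\infty([0,T]\times\T^3)$ with $\|V\|_{L^2L^\infty}\le B$
and every smooth solution of $i\pt v+\Delta v=Vv$.
\end{prpstn}

\begin{proof}
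Otherwise there are such pairs $(V_n,v_n)$ with $\|v_n(t)\|_0=1$ for all $t$ and
$v_n\to0$ in $L^2((0,T)\times\Sigma)$. Let $e=m/|m|$.

\emph{Step 1: compactness in the direction $e$.} Use Lemma \ref{nonres} with a
function $\theta$ of $m\cdot x$ supported in $\Sigma$, so that
$\mathcal J\subset\Z m$. It gives
$\limsup_n\int_0^T\|Q_\gamma v_n\|_0^2\,dt\le C/\gamma$. By Duhamel's formula,
$t\mapsto\|Q_\gamma v_n(t)\|_0$ is $\frac12$-H\"older with constant $B$.
Therefore
\[
\lim_{\gamma\to\infty}\limsup_{n\to\infty}\|Q_\gamma v_n\|_{L^\infty L^2}=0 .
\]
Let $J_\eps v(x)=\int\rho(s)v(x-\eps se)\,ds$, where
$0\le\rho\in C_0^\infty(-1,1)$ and $\int\rho=1$. Since $q_\gamma(l)=1$ for
$|m\cdot l|\ge2\gamma$, we have
$\|v-J_\eps v\|_0\le2\|Q_\gamma v\|_0+2\gamma\eps\|v\|_0$. Hence
\begin{equation}\label{reps}
r(\eps):=\limsup_{n\to\infty}\|v_n-J_\eps v_n\|_{L^\infty L^2}\to0
\qquad\text{as }\eps\to0 .
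\end{equation}

\emph{Step 2: a Carleman estimate.} Off the plane $\{m\cdot x\equiv c\}$, let
$y=1+z/|m|$, where $z\in(0,2\pi)$ represents $m\cdot x-c$ modulo $2\pi$. Then
$1<y<8$ and $\nabla y=e$. Write $\partial_y=e\cdot\nabla$ and
\[
\Phi=\tau\beta(t)(y^2-100),\qquad\beta(t)=\frac1{t(T-t)} .
\]
Let $g$ be smooth on $[0,T]\times\T^3$ and vanish near the plane. The function
$w=e^\Phi g$ vanishes to infinite order at $t=0$ and $t=T$. We have
$e^\Phi(i\pt+\Delta)g=L_1w+L_2w$, where
\[
L_1=i\pt+\Delta+\Phi_y^2,\qquad L_2=-2\Phi_y\partial_y-\Phi_{yy}-i\Phi_t
\]
are symmetric and antisymmetric, respectively. As $\Phi_{yyy}=0$,
\[
\iint[L_1,L_2]w\,\bar w=\iint4\Phi_{yy}|\partial_yw|^2
+(4\Phi_{yy}\Phi_y^2+\Phi_{tt})|w|^2
+4\Phi_{ty}\,\mathrm{Im}(\bar w\,\partial_yw).
\]
The last integrand is at most
$8\tau\beta|\partial_yw|^2+2\tau y^2\beta^{-1}\dot\beta^2|w|^2$ in modulus.
Moreover $\beta^{-1}\dot\beta^2+|\ddot\beta|\le C\beta^3$, while
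$4\Phi_{yy}=8\tau\beta$ and $4\Phi_{yy}\Phi_y^2\ge32\tau^3\beta^3$. For large
$\tau$ the integral is thus at least $\tau^3\iint\beta^3|w|^2$. Expanding the
square of $L_1w+L_2w$, we obtain
\[
\|L_1w\|_{L^2L^2}^2+\tau^3\|\beta^{3/2}w\|_{L^2L^2}^2
\le\|e^\Phi(i\pt+\Delta)g\|_{L^2L^2}^2 .
\]
Since $\frac d{dt}\|w\|_0^2=2\,\mathrm{Im}(L_1w,w)$ and $\beta\ge4/T^2$, it
follows that
\begin{equation}\label{carl}
\|e^\Phi g\|_{L^\infty L^2}\le C\tau^{-3/4}\|e^\Phi(i\pt+\Delta)g\|_{L^2L^2}.
\end{equation}

\emph{Step 3.} Let $0\le\chi\le1$ be a smooth function of $m\cdot x$ which
vanishes near the plane and equals $1$ outside the slab of parameter $\eta/2$.
Take $g=\chi J_\eps v_n$. Then
\[
(i\pt+\Delta)g=\chi J_\eps(V_nv_n)
+(2\chi_y\partial_y+\chi_{yy})J_\eps v_n .
\]
For small fixed $\eps$, the norm of the last term in $L^2L^2$ is at most
$C\eps^{-1}\|v_n\|_{L^2((0,T)\times\Sigma)}$, which tends to $0$. The function
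$\sigma=\chi e^\Phi$ takes values in $[0,1]$ and is Lipschitz in $x$, uniformly
in $t$. Thus $\|[\sigma,J_\eps]\|\le C_\tau\eps$, and
\[
\|\sigma J_\eps(V_nv_n)(t)\|_0\le\|V_n(t)\|_{L^\infty}
\big(\|\sigma v_n(t)\|_0+C_\tau\eps\big).
\]
By \eqref{reps} and \eqref{carl}, the number
$X=\limsup_n\|\sigma v_n\|_{L^\infty L^2}$ satisfies
\[
X\le r(\eps)+CB\tau^{-3/4}(X+C_\tau\eps).
\]
Fix $\tau$ with $CB\tau^{-3/4}\le\frac12$ and let $\eps\to0$, to get $X=0$. As
$\sigma$ is bounded below on $[T/3,2T/3]\times(\T^3\setminus\Sigma)$, we find
that $v_n\to0$ in $L^2((T/3,2T/3)\times\T^3)$. This contradicts
$\|v_n(t)\|_0=1$.
\end{proof}

For $\nu\in\Z^3\setminus\{0\}$, the average along the closed geodesics of
direction $\nu$ is
\[
f^\nu(x)=\frac1{2\pi}\int_0^{2\pi}f(x+s\nu)\,ds
=\sum_{k\cdot\nu=0}\hat f(k)e^{ik\cdot x}.
\]
Hypothesis (H) enters the paper only through the following consequence.

\begin{crllr}\label{slabH}
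Assume {\rm(H)} and let $T,B>0$. There is $C_1>0$ such that, for $V$ and $v$ as
in Proposition \ref{slab} and for all $\nu\in\Z^3\setminus\{0\}$,
\[
\|v(0)\|_0^2\le C_1\int_0^T\!\!\int_{\T^3}(a^2)^\nu|v|^2\,dx\,dt .
\]
\end{crllr}

\begin{proof}
From any sequence $(\nu_j)$ we can extract a subsequence along which the
indicator of $\{k:\ k\cdot\nu_j=0\}$ converges pointwise on $\Z^3$. The limit is
the indicator of a subgroup $\Gamma$ of rank at most $2$, so $\Gamma$ is
orthogonal to some $\nu\in\Z^3\setminus\{0\}$. Then $(a^2)^{\nu_j}$ converges
uniformly to $\sum_{k\in\Gamma}\widehat{a^2}(k)e^{ik\cdot x}$. This is the
average of the translates of $a^2$ by the compact group
$\{x:\ k\cdot x\in2\pi\Z\ \text{for all }k\in\Gamma\}$, which contains $\R\nu$.
It is therefore positive on $\omega+\R\nu$, and by (H) it has a positive lower
bound on some slab.

So the closure of the family $\{(a^2)^\nu\}$ in $C(\T^3)$ is compact, and each
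of its elements has a positive lower bound on a slab. By compactness, finitely
many slabs and a single lower bound serve for the whole family. Apply
Proposition \ref{slab} to each of these slabs.
\end{proof}

Given an integer $\Lambda\ge1$, join two distinct points $k,l\in\Z^3$ by an edge
when $|k-l|\le\Lambda$ and $\big||k|^2-|l|^2\big|\le\Lambda$. The connected
components of this graph are called \emph{clusters}. The \emph{rank} of a
connected subgraph is the dimension of the space spanned by the differences of
its vertices. We include a proof of the known fact that we need.

\begin{lmm}\label{cluster}
All clusters are finite, and only finitely many have rank $3$.
\end{lmm}

\begin{proof}
We show by induction that a connected subgraph of rank at most $r$ has at most
$n_r=n_r(\Lambda)$ vertices. Clearly $n_0=1$. Take a connected subgraph of rank
$r\ge1$, whose differences span $Y$, and one of its vertices $k$. Starting from
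$k$, build a connected subgraph one edge at a time, until its edges span $Y$.
Before the last step it has at most $n_{r-1}$ vertices. So every edge used has
an endpoint within distance $\Lambda n_{r-1}$ of $k$.

An edge from $l$ to $l+j$ satisfies $|l\cdot j|\le\Lambda^2$. Hence $Y$ has a
basis of integer vectors $j_i$ with $|j_i|\le\Lambda$ and
$|k\cdot j_i|\le\Lambda^2(1+n_{r-1})$. There are finitely many such bases, so the
projection of $k$ on $Y$ is bounded in terms of $\Lambda$. The projection on
$Y^\perp$ is the same for all vertices, and the induction is complete. When
$r=3$ we have bounded $k$ itself.
\end{proof}

We can now state the main linear result.

\begin{thrm}\label{weakobs}
Assume {\rm(H)}. Let $V_1,V_2\in L^1(0,T;C(\T^3))$, with $V_1$ real and
\begin{equation}\label{avB}
\|V_1^\nu\|_{L^2L^\infty}\le B\qquad\text{for all }\nu\in\Z^3\setminus\{0\}.
\end{equation}
There is $C>0$ such that every solution $v\in C([0,T];L^2)$ of
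\begin{equation}\label{lin}
i\pt v+\Delta v=V_1v+V_2\bar v+f,\qquad f\in L^1L^2,
\end{equation}
satisfies
\[
\|v\|_{L^\infty L^2}\le C\big(\|av\|_{L^2L^2}+\|f\|_{L^1L^2}+\|v(0)\|_{-2}\big).
\]
\end{thrm}

\begin{proof}
By Gronwall's lemma, it suffices to bound $\|v(0)\|_0$ when $f=0$. Write
$\phi=v(0)$, and let $C_1$ be the constant of Corollary \ref{slabH}.

\emph{Step 1: smooth potentials.} Suppose that $V_1,V_2$ are trigonometric
polynomials in $x$, smooth in $t$, with frequencies of size at most $\Lambda$.
In this step $C_V$ may depend on $V_1,V_2,a,T,B$, but not on $\Lambda$. Let
$\mathcal C_0$ be the union of the clusters that have rank $3$ or meet
$\{|k|^2\le\Lambda\}$. It is a finite set. Let
$\mathcal C_1,\mathcal C_2,\dots$ be the other clusters, and $\Pi_p$ the
projection on the frequencies in $\mathcal C_p$. We claim that
\begin{equation}\label{claim}
\|(1-\Pi_0)\phi\|_0^2\le2C_1\int_0^T\|av\|_0^2\,dt+C_V\Lambda^{-1}\|\phi\|_0^2 .
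\end{equation}
The function $c=e^{-it\Delta}v$ solves $\dot c=A(t)c$, where
\[
\widehat{A(t)c}\,(k)=-i\sum_l\hat V_1(t,k-l)e^{it(|k|^2-|l|^2)}\hat c(l)
-i\sum_l\hat V_2(t,k+l)e^{it(|k|^2+|l|^2)}\overline{\hat c(l)} .
\]
Define $\tilde A(t)$ by keeping in the first sum only the pairs $(k,l)$ that lie
in the same $\mathcal C_p$, and in the second only the pairs in $\mathcal C_0$.
Both real-linear operators have norm at most $C_V$ on $L^2$. In every discarded
term the exponential has a frequency larger than $\Lambda$ in modulus. An
integration by parts shows that $\mathcal R(t)=\int_0^t(A-\tilde A)\,ds$ has norm
at most $C_V/\Lambda$. Now $z=(1-\mathcal R)c$ solves
\[
\dot z=\tilde Az+(\tilde A\mathcal R-\mathcal RA)c,\qquad z(0)=\phi .
\]
By Gronwall's lemma, the solution of $\frac d{dt}\tilde c=\tilde A\tilde c$,
$\tilde c(0)=\phi$, therefore satisfies
\begin{equation}\label{aver}
\|c-\tilde c\|_{L^\infty L^2}\le C_V\Lambda^{-1}\|\phi\|_0 .
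\end{equation}
The operator $e^{-it\Delta}a^2e^{it\Delta}$ has matrix
$\widehat{a^2}(k-l)e^{it(|k|^2-|l|^2)}$. Consider its part with $k$ and $l$ in
different sets $\mathcal C_p$. The integral of this part over $(0,t)$ has norm
at most
\[
T\sum_{|j|>\Lambda}|\widehat{a^2}(j)|+\frac2\Lambda\sum_j|\widehat{a^2}(j)|
\le\frac C\Lambda .
\]
Put $v_p=e^{it\Delta}\Pi_p\tilde c$. Using \eqref{aver}, integrating by parts in
$t$, and noting that $\|\frac d{dt}\tilde c\|_0\le C_V\|\phi\|_0$, we get
\begin{equation}\label{decouple}
\sum_{p\ge0}\int_0^T\|av_p\|_0^2\,dt\le\int_0^T\|av\|_0^2\,dt
+C_V\Lambda^{-1}\|\phi\|_0^2 .
\end{equation}

Fix $p\ge1$, and choose $\nu\in\Z^3\setminus\{0\}$ orthogonal to all the
differences of points of $\mathcal C_p$. Then
$\|av_p\|_0^2=\int(a^2)^\nu|v_p|^2\,dx$. Moreover, the truncated operators built
from $(V_1,V_2)$ and from $(V_1^\nu,0)$ agree on the range of $\Pi_p$. Let $w_p$
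be the smooth solution of
\[
i\pt w_p+\Delta w_p=V_1^\nu w_p,\qquad w_p(0)=\Pi_p\phi .
\]
Estimate \eqref{aver} holds for $(V_1^\nu,0)$ with a constant independent of
$\nu$. It gives $\|w_p-v_p\|_{L^\infty L^2}\le C_V\Lambda^{-1}\|\Pi_p\phi\|_0$.
By \eqref{avB} and Corollary \ref{slabH} applied to $w_p$,
\[
\|\Pi_p\phi\|_0^2\le2C_1\int_0^T\|av_p\|_0^2\,dt
+C_V\Lambda^{-2}\|\Pi_p\phi\|_0^2 .
\]
Summing over $p\ge1$ and using \eqref{decouple} proves \eqref{claim}.

\emph{Step 2: general potentials.} If the theorem fails, there are solutions
$v_n$ with $f=0$ such that $\|v_n(0)\|_0=1$, $\|v_n(0)\|_{-2}\to0$ and
$av_n\to0$ in $L^2L^2$. Extend $V_j$ by zero in time. Convolve it with a
nonnegative mollifier in $t$ and a Fej\'er kernel in $x$, to obtain $V_j^\eps$
with $\|V_j-V_j^\eps\|_{L^1L^\infty}\le\eps$. These operations do not increase
the $L^1L^\infty$ norms, and they preserve \eqref{avB} with the same $B$.

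Let $v_n^\eps$ solve the equation with potentials $V_j^\eps$ and initial value
$v_n(0)$. Then $\|v_n^\eps-v_n\|_{L^\infty L^2}\le C\eps$, with $C$ independent
of $n$ and $\eps$. Apply \eqref{claim} to $v_n^\eps$ and let $n\to\infty$. Since
$\Pi_0v_n(0)\to0$ and $C_1$ does not depend on $\eps$, we obtain
$1\le C\eps^2+C_{V^\eps}\Lambda^{-1}$. Letting $\Lambda\to\infty$ and then
$\eps\to0$ gives a contradiction.
\end{proof}

\section{Preliminaries}

This section prepares the tools for the nonlinear problem.

\subsection{The solution space and its properties}

Let $Z(I)=L^4(I;C(\T^3))$ and
$\|u\|_{S(I)}=\|u\|_{L^\infty H^1}+\|u\|_{Z(I)}$. For $N=2,4,8,\dots$, let $P_N$
be the projection on the frequencies $N\le|k|<2N$, and let $P_1$ be the
projection on $|k|<2$. The scale-invariant Strichartz estimate
(\cite{B93,BD}, \cite[Theorem 1.1]{KV}) reads
\begin{equation}\label{stri}
\|W(t)P_N\phi\|_{L^q([0,1]\times\T^3)}\le C_qN^{\frac32-\frac5q}\|P_N\phi\|_0,
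\qquad q>\tfrac{10}3 .
\end{equation}
We use two auxiliary norms:
\[
|\phi|_\flat=\sup_NN^{-1/2}\sum_k|\widehat{P_N\phi}(k)|,\qquad
|\phi|_*=\sup_{x\in\T^3,\ |e|=1}\Big(\int_0^1|\phi(x+se)|^4\,ds\Big)^{1/4}.
\]
The first is invariant under $W(t)$, and $|\phi|_\flat\le C\|\phi\|_1$ by the
Cauchy-Schwarz inequality.

\begin{lmm}[Strichartz estimates]\label{strich}
For every bounded interval $I$ and every $\phi\in H^1$,
\begin{align}
\|W(t)\phi\|_{Z(I)}&\le C_I\|\phi\|_1^{14/15}|\phi|_\flat^{1/15},\label{L4}\\
\big\|\,|W(t)\phi|_*\big\|_{L^8(I)}&\le C_I\|\phi\|_1 .\label{L8}
\end{align}
\end{lmm}

\begin{proof}
We may take $I=[0,1]$. Let $p\in\{4,8\}$, and suppose that functions
$f_N\ge0$ on $I$ satisfy
\begin{equation}\label{fN}
\|f_N\|_{L^r}\le N^{\frac2p-\frac2r}b_N\qquad\text{whenever }
\Big|\frac1r-\frac1p\Big|\le\frac1{60}.
\end{equation}
Expand $(\sum_Nf_N)^p$ and order the factors so that $N_1\le\dots\le N_p$. Apply
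H\"older's inequality with $\frac1r=\frac1p-\frac1{60}$ for the first factor,
$\frac1r=\frac1p+\frac1{60}$ for the last, and $r=p$ for the others. This gives
\begin{equation}\label{sum}
\Big\|\sum_Nf_N\Big\|_{L^p}^p\le C\sum_{N_1\le\dots\le N_p}
\Big(\frac{N_1}{N_p}\Big)^{1/30}b_{N_1}\cdots b_{N_p}\le C\sum_Nb_N^p .
\end{equation}
In the last step we bounded the product by $\sum_jb_{N_j}^p$, and summed first
over the dyadic indices other than $N_j$.

Set $c_N=N\|P_N\phi\|_0$ and $d_N=N^{-1/2}\sum_k|\widehat{P_N\phi}(k)|\le Cc_N$.
For $f_N(t)=\|W(t)P_N\phi\|_{L^\infty}$, Bernstein's inequality and \eqref{stri}
give
\[
\|f_N\|_{L^{7/2}}\le CN^{\frac12-\frac47}c_N,\qquad
\|f_N\|_{L^\infty}\le N^{\frac12}d_N .
\]
For $r\ge\frac{15}4$ we have $1-\frac7{2r}\ge\frac1{15}$. By interpolation,
\eqref{fN} holds with $p=4$ and $b_N=Cc_N^{14/15}d_N^{1/15}$. Since
$\sum c_N^2\le C\|\phi\|_1^2$ and $d_N\le|\phi|_\flat$, \eqref{sum} yields
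\eqref{L4}.

A function $w$ with frequencies in $|k|<2N$ satisfies $w=\rho_N*w$, where
$|\rho_N(x)|\le C\sum_{j\in\Z^3}N^3(1+N|x+2\pi j|)^{-10}$. Thus
$|w|^4\le C|\rho_N|*|w|^4$. The integral of $|\rho_N|$ on any unit segment is at
most $CN^2$, so $|w|_*\le CN^{1/2}\|w\|_{L^4}$. For $f_N(t)=|W(t)P_N\phi|_*$,
\eqref{stri} and Bernstein's inequality now give
\[
\|f_N\|_{L^4}\le CN^{-1/4}c_N,\qquad\|f_N\|_{L^\infty}\le CN^{1/4}c_N .
\]
Hence \eqref{fN} holds with $p=8$ and $b_N=Cc_N$, and \eqref{L8} follows.
\end{proof}

We record some consequences. By Minkowski's inequality, if $|I|\le T$,
$t_0\in I$ and $\pt u+iD^2u=g$ on $I$, then
\begin{equation}\label{duh}
\|u\|_{S(I)}+\big\|\,|u|_*\big\|_{L^8(I)}
\le C_T\big(\|u(t_0)\|_1+\|g\|_{L^1H^1}\big).
\end{equation}
The chain rule and H\"older's inequality give
\begin{align}
\|F(u)\|_{L^1H^1}&\le C\|u\|_Z^4\|u\|_{L^\infty H^1},\label{F1}\\
\|F(u)-F(v)\|_{L^1H^1}&\le C(\|u\|_Z+\|v\|_Z)^3(\|u\|_S+\|v\|_S)\|u-v\|_S .
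\label{F2}
\end{align}
The space $X^1([0,1])$ embeds in the atomic space $U^4_\Delta H^1$
(see \cite{HTT} or \cite[Section 1]{KV}). Applying \eqref{L4} to each atom shows
that it embeds in $S([0,1])$. So the theorem of Ionescu and Pausader provides,
for $E(u_0)\le R$, a solution $w$ of \eqref{open} with $h=0$, $w(0)=u_0$ and
\begin{equation}\label{IPb}
\|w\|_{S([0,1])}\le M(R).
\end{equation}

Since $H^1\subset L^6$ and $L^{6/5}\subset H^{-1}$, the maps $E':H^1\to H^{-1}$
and $K:H^1\to H^1$ are Lipschitz on bounded sets, and they vanish at $0$. They
are also sequentially continuous for the weak topologies, by Rellich's theorem.

\begin{lmm}\label{energy}
If $u\in S([0,T])$ solves \eqref{open} with $h\in L^1H^1$, then
\[
E(u(t))=E(u(0))+\int_0^t\mathrm{Re}\,(E'(u),h)\,ds .
\]
\end{lmm}

\begin{proof}
Let $P_{\le N}=\sum_{N'\le N}P_{N'}$ and $u_N=P_{\le N}u$. By \eqref{duh} and
\eqref{F1}, $u_N\to u$ in $S$. The identity holds for $u_N$, which solves
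\eqref{open} with $h_N=P_{\le N}h+i(F(u_N)-P_{\le N}F(u))$. By \eqref{F2},
$h_N\to h$ in $L^1H^1$. As $E'(u_N)\to E'(u)$ in $L^\infty H^{-1}$, we may pass
to the limit.
\end{proof}

\subsection{Propagation of compactness and regularity}

The first result holds for every nonempty open set $\omega$.

\begin{prpstn}\label{compact}
Let $(u_n)$ be a bounded sequence in $S([0,T])$ of solutions of
$\pt u_n+iE'(u_n)=h_n$. Suppose that
\[
h_n\to0\ \text{ in }L^1H^1,\qquad u_n\to0\ \text{ in }L^\infty L^2,\qquad
G^*E'(u_n)\to0\ \text{ in }L^2L^2 .
\]
Then $u_n\to0$ in $S([0,T])$.
\end{prpstn}

\begin{proof}
We have $\|F(u_n)\|_{L^1L^2}\le\|u_n\|_Z^4\|u_n\|_{L^\infty L^2}\to0$, and
$F(u_n)$ is bounded in $L^\infty H^{-1}$. So $F(u_n)\to0$ in $L^2H^{-1}$, and
\begin{equation}\label{GD}
G^*D^2u_n\to0\quad\text{in }L^2L^2 .
\end{equation}
As $G^*D^2-aD=[D^{-1},a]D^2$ is bounded on $L^2$, also $aDu_n\to0$ in $L^2L^2$.
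By \eqref{F1}, $v_n=e^{it}Du_n$ solves a Schr\"odinger equation whose source is
bounded in $L^1L^2$. Lemma \ref{nonres} with $\theta=a$ gives
\[
\limsup_{n\to\infty}\int_0^T\|Q_\gamma u_n\|_1^2\,dt\le C/\gamma .
\]
The support of $1-q_\gamma$ has at most $C\gamma N^2$ points $l$ with $|l|<2N$.
By the Cauchy-Schwarz inequality,
\[
|\phi|_\flat\le C\|Q_\gamma\phi\|_1+C\gamma^{1/2}\|\phi\|_{1/2}.
\]
By interpolation $u_n\to0$ in $L^\infty H^{1/2}$. Letting $n\to\infty$ and then
$\gamma\to\infty$, we obtain $\int_0^T|u_n(t)|_\flat^2\,dt\to0$. Choose
$t_n\in[0,T]$ with $|u_n(t_n)|_\flat\to0$. By \eqref{L4},
\[
\|W(t-t_n)u_n(t_n)\|_{Z([0,T])}\to0 .
\]
Duhamel's formula, \eqref{duh} and \eqref{F1} then provide $\eps_n\to0$ such that
\[
\|u_n\|_{Z(I)}\le\eps_n+C\|u_n\|_{Z(I)}^4
\]
for every interval $I$ with $t_n\in I\subset[0,T]$. Let $I$ grow continuously
from $\{t_n\}$ to $[0,T]$. We find $\|u_n\|_{Z([0,T])}\le2\eps_n$ for large $n$.

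By \eqref{F1} again, $F(u_n)\to0$ in $L^1H^1$, so $u_n-W(t)u_n(0)\to0$ in $S$.
In view of \eqref{GD}, $G^*W(t)D^2u_n(0)\to0$ in $L^2L^2$. Corollary
\ref{freeobs} gives $\|u_n(0)\|_1\to0$, and the result follows.
\end{proof}

We turn to regularity. The use of difference quotients in time goes back to
\cite{BLR}.

\begin{prpstn}\label{analytic}
Assume {\rm(H)}. Let $u\in S([0,T])$ solve $\pt u+iE'(u)=0$, with $\pt u=0$ in
$\omega\times(0,T)$. Then $u\in C^\infty([0,T/2];H^2)$, and for some $M>0$
\[
\sup_{0\le t\le T/2}\|\pt^ku(t)\|_2\le M^{k+1}k!\qquad\text{for all }k\ge0 .
\]
\end{prpstn}

\begin{proof}
The linearized equation is \eqref{lin} with
\begin{equation}\label{V}
V_1=1+3|u|^4,\qquad V_2=2|u|^2u^2 .
\end{equation}
Both potentials lie in $L^1(0,T;C(\T^3))$. Covering a closed geodesic by unit
segments shows that $|V_1^\nu(t,x)|\le1+C|u(t)|_*^4$, uniformly in $\nu$. So
\eqref{avB} follows from \eqref{duh} and \eqref{F1}. Theorem \ref{weakobs} is
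thus available on every interval $I=[0,T']$ with $T'<T$. Let
$\delta_\eta w=\eta^{-1}(w(\cdot+\eta)-w)$ and $u_k=\pt^ku$.

\emph{Step 1: $u\in C(I;H^2)$.} The function $v=\delta_\eta u$ vanishes in
$\omega$ and solves \eqref{lin} with
\begin{equation}\label{feta}
f=(V_1^{(\eta)}-V_1)v+(V_2^{(\eta)}-V_2)\bar v .
\end{equation}
Here $V_j^{(\eta)}$ is the mean over $s\in[0,1]$ of the expression \eqref{V}
evaluated at $u+s\eta\delta_\eta u$. Translations are continuous in $Z$, so
$V_j^{(\eta)}\to V_j$ in $L^1L^\infty$. For small $\eta$, the term $f$ can be
absorbed in Theorem \ref{weakobs}, and
\[
\|\delta_\eta u\|_{L^\infty(I;L^2)}\le C\|\delta_\eta u(0)\|_{-2}
\le C\|E'(u)\|_{L^\infty H^{-1}} .
\]
Thus $D^2u+F(u)=i\pt u\in L^\infty(I;L^2)$. For almost every $t$, $u(t)$ is
bounded, hence $u(t)\in H^2$. An integration by parts gives
$\mathrm{Re}\,(D^2u,F(u))\ge0$, so $\|u(t)\|_2\le\|\pt u(t)\|_0$. Since $H^2$ is
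an algebra, $F(u)\in L^\infty(I;H^2)$. Duhamel's formula gives $u\in C(I;H^2)$.

\emph{Step 2: an estimate in $H^2$.} Let $v\in C(I;H^2)$ vanish in $\omega$ and
solve \eqref{lin} with $f\in L^1H^2$. Then $D^2v$ also vanishes in $\omega$. It
solves \eqref{lin} with source $D^2f+[D^2,V_1]v+[D^2,V_2]\bar v$. By the Sobolev
embeddings,
\[
\|[D^2,V]v\|_0\le2\|\nabla V\|_{L^6}\|\nabla v\|_{L^3}
+\|\Delta V\|_0\|v\|_{L^\infty}\le C\|V\|_2\|v\|_{7/4}.
\]
Apply Theorem \ref{weakobs} to $D^2v$, and interpolate $H^{7/4}$ between $L^2$
and $H^2$. We obtain
\begin{equation}\label{H2}
\|v\|_{L^\infty H^2}\le C_I\big(\|v\|_{L^\infty L^2}+\|f\|_{L^1H^2}\big).
\end{equation}

\emph{Step 3: smoothness.} Suppose that $u\in C^k(I;H^2)$ for all the intervals
$I$ above. By the equation, $u_k\in C^1(I;L^2)$, so $\delta_\eta u_k$ is bounded
in $L^\infty L^2$. It also vanishes in $\omega$. We claim that it is bounded in
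$L^\infty H^2$. For $k=0$ this follows from \eqref{H2} and \eqref{feta}, since
now $V_j^{(\eta)}\to V_j$ in $L^\infty H^2$. For $k\ge1$, Leibniz's rule gives
\begin{equation}\label{uk}
i\pt u_k+\Delta u_k=V_1u_k+V_2\bar u_k+R_k .
\end{equation}
Here $R_k$ collects the terms of $\pt^kF(u)$ in which at least two of the five
factors are differentiated. It involves only $u_0,\dots,u_{k-1}$, so $R_k$,
$V_1$ and $V_2$ belong to $C^1(I;H^2)$. Hence $\delta_\eta u_k$ solves
\eqref{lin} with a source bounded in $L^\infty H^2$, and the claim follows from
\eqref{H2}.

Thus $u_{k+1}\in L^\infty H^2$. It solves a Schr\"odinger equation with source in
$L^\infty H^2$, so it belongs to $C(I;H^2)$. By induction
$u\in C^\infty(I;H^2)$.

\emph{Step 4: analyticity.} Fix $I=[0,T/2]$. Let
$b_k=\|u_k\|_{L^\infty H^2}/k!$, and form the formal series
$g(z)=\sum_{k\ge1}b_kz^k$. For $k\ge1$, \eqref{H2}, \eqref{uk} and
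$iu_k=D^2u_{k-1}+\pt^{k-1}F(u)$ give
\[
\|u_k\|_{L^\infty H^2}\le C\big(\|u_{k-1}\|_{L^\infty H^2}
+\|\pt^{k-1}F(u)\|_{L^\infty H^2}+\|R_k\|_{L^\infty H^2}\big),
\]
with $C$ independent of $k$. By Leibniz's rule and the algebra property, there
is $C_0\ge1$ such that each $b_k$ is at most the coefficient of $z^k$ in
$C_0(z+g^2)(1+g)^5$. That coefficient involves only $b_1,\dots,b_{k-1}$. So the
partial sums $g_n$ of $g$ satisfy, for $z>0$,
\[
g_0=0,\qquad g_n(z)\le C_0\big(z+g_{n-1}(z)^2\big)\big(1+g_{n-1}(z)\big)^5 .
\]
Take $\delta=1/(64C_0)$ and $z=\delta^2$. By induction $g_n(z)\le\delta$ for all
$n$. Hence $b_k\le\delta^{-2k}$ for $k\ge1$.
\end{proof}

\begin{crllr}\label{ucp}
Under the assumptions of Proposition \ref{analytic}, $u=0$.
\end{crllr}

\begin{proof}
We use the classical elliptic Carleman estimate
(\cite[Chapter VIII]{Hor}, \cite{LRL}). Let $\psi\in C^\infty(\T^3;\R)$ have no
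critical point outside $\omega$, and let $\varrho=e^{\lambda\psi}$ with $\lambda$
large. Then, for all large $\tau$ and all $w\in H^2$ vanishing in $\omega$,
\begin{equation}\label{ell}
\tau^{3/2}\|e^{\tau\varrho}w\|_0\le C\|e^{\tau\varrho}\Delta w\|_0 .
\end{equation}
Such a $\psi$ exists. Choose a box $I_1\times I_2\times I_3\subset\omega$ and take
$\psi=\sum\psi_j(x_j)$, where $\psi_j'$ vanishes only in $I_j$.

The function $\pt u$ solves \eqref{lin} with the potentials \eqref{V} and $f=0$.
Let $w_k$ be its Taylor coefficients at $t_0=T/4$. They belong to $H^2$ and
vanish in $\omega$. Identify the Taylor coefficients in \eqref{lin}. By
Proposition \ref{analytic} and $H^2\subset L^\infty$, there is $M$ such that
\[
\|w_k\|_0\le M^{k+1},\qquad
|\Delta w_k|\le(k+1)|w_{k+1}|+\sum_{j\le k}M^{k-j+1}|w_j| .
\]
Set $X_k=(2M)^{-k}\|e^{\tau\varrho}w_k\|_0$. By \eqref{ell},
\[
\tau^{3/2}X_k\le CM\Big(2(k+1)X_{k+1}+\sum_{j\le k}2^{j-k}X_j\Big).
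\]
Summing over $k<n$ gives
\[
\tau^{3/2}\sum_{k<n}X_k\le4CMn\Big(\sum_{k<n}X_k+X_n\Big).
\]
With $n=\lfloor\tau^{3/2}/(8CM)\rfloor$ we get $X_0\le X_n$, that is,
\[
\|w_0\|_0\le M2^{-n}e^{\tau(\max\varrho-\min\varrho)} .
\]
Letting $\tau\to\infty$ shows that $\pt u(t_0)=0$. So $E'(u(t_0))=0$, and pairing
with $u(t_0)$ gives $u(t_0)=0$. By Lemma \ref{energy}, $u=0$ on $[0,T]$.
\end{proof}

Theorem \ref{main3} is Corollary \ref{ucp} applied to $e^{-it}u$.

\section{Nonlinear systems}

We now study the closed-loop system
\begin{equation}\label{closed}
\pt u+iE'(u)=-K(u),\qquad u(0)=u_0\in H^1(\T^3).
\end{equation}
The set $\omega$ is arbitrary unless (H) is mentioned. Note that
$\frac12\|u\|_1^2\le E(u)\le C_R\|u\|_1^2$ when $E(u)\le R$.

\begin{thrm}\label{wp}
System \eqref{closed} has a unique solution which belongs to $S([0,T])$ for all
$T>0$. It satisfies
\begin{equation}\label{diss}
E(u(t))=E(u_0)-\int_0^t\|G^*E'(u)\|_0^2\,ds ,
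\end{equation}
and, if $E(u_0)\le R$,
\begin{equation}\label{Sb}
\|u\|_{S([0,T])}\le C(R,T)\|u_0\|_1 .
\end{equation}
\end{thrm}

\begin{proof}
The $Z$ norm of a given function is small on short intervals. So uniqueness
follows from \eqref{duh}, \eqref{F2} and the Lipschitz property of $K$. The same
argument gives uniqueness for \eqref{open} with a given $h\in L^1H^1$. Identity
\eqref{diss} is a case of Lemma \ref{energy}.

Let $E(u_0)\le R$. Let $w$ be as in \eqref{IPb}, with $M=M(R)\ge1$. We seek
$u=w+r$ on $[0,\tau]$, $\tau\le1$. Given $\eta\in(0,1)$, divide $[0,\tau]$ into
at most $1+(M/\eta)^4$ intervals $I_j=[t_j,t_{j+1}]$ with
$\|w\|_{Z(I_j)}\le\eta$. If $r(t_j)$ is known, consider
\[
\Gamma(r)=W(t-t_j)r(t_j)
-\int_{t_j}^tW(t-s)\big[iF(w+r)-iF(w)+K(w+r)\big]\,ds
\]
on the closed ball of radius $\eta$ in $S(I_j)$. By \eqref{duh} and \eqref{F2},
its Lipschitz constant is at most $C\eta^3M+C_R\tau$, and
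$\|\Gamma(0)\|_S\le C\|r(t_j)\|_1+C_R\tau$. Fix $\eta=\eta(R)$ with
$C\eta^3M\le\frac14$, and require $C_R\tau\le\frac14$. Then $\Gamma$ has a fixed
point with
\[
\|r\|_{S(I_j)}\le2C\|r(t_j)\|_1+2C_R\tau ,
\]
provided that the right side is at most $\eta$. Since $r(0)=0$ and the number of
intervals is bounded independently of $\tau$, this holds for all $j$ once
$\tau=\tau(R)$ is small enough.

We obtain a solution on $[0,\tau(R)]$ whose $S$ norm is bounded in terms of $R$.
By \eqref{diss} the construction can be repeated with the same $\tau$. The
solution is therefore global, and $\|u\|_{Z([0,T])}\le C(R,T)$. Finally,
\eqref{diss} gives $\|u\|_{L^\infty H^1}\le C_R\|u_0\|_1$, and \eqref{Sb} follows
from \eqref{duh} and \eqref{F1}.
\end{proof}

\begin{lmm}\label{weak}
Let $(u_n)$ be solutions of \eqref{closed} with $E(u_n(0))\le R$, and let $T>0$.
A subsequence converges in $C([0,T];L^2)$, and weakly in $H^1$ at each time, to a
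solution $u\in S([0,T])$ of the same equation.
\end{lmm}

\begin{proof}
The sequence is bounded in $S([0,T])$, and $\pt u_n$ is bounded in
$L^\infty H^{-1}$. Ascoli's theorem gives the convergence. By the weak continuity
of $F$ and $K$, the limit satisfies Duhamel's formula in $H^{-1}$. It lies in
$L^\infty H^1$, and in $L^4L^\infty$ by Fatou's lemma. Hence
$F(u),K(u)\in L^1H^1$, and $u\in S([0,T])$ by \eqref{duh}.
\end{proof}

The following statement contains Theorem \ref{main1} and the stabilization part
of Theorem \ref{main4}.

\begin{thrm}\label{stab}
There is $\kappa>0$ with the following property. For every $R>0$ there are
$\delta'>0$ and $C_R>0$ such that the solution of \eqref{closed} satisfies
\eqref{decay} whenever $E(u_0)\le R$ and $\|u_0\|_0\le\delta'$. Under {\rm(H)},
the condition on $\|u_0\|_0$ is not needed.
\end{thrm}

We deduce it from a nonlinear observability inequality.

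\begin{prpstn}\label{obs}
Let $T,R>0$. There are $\beta>1$ and $\delta>0$ such that the solution of
\eqref{closed} satisfies
\begin{equation}\label{obsin}
E(u_0)\le\beta\int_0^T\|G^*E'(u)\|_0^2\,dt
\end{equation}
whenever $E(u_0)\le R$ and $\|u_0\|_0\le\delta$. Under {\rm(H)}, the condition on
$\|u_0\|_0$ is not needed.
\end{prpstn}

\noindent{\bf Proof of Theorem \ref{stab}.}
Take $T=1$, and write $\beta_R,\delta_R$ for the constants of Proposition
\ref{obs}. Let $\eps_0=\min(1,\delta_1^2/2)$. If $E(u(n))\le\eps_0$, then
$\|u(n)\|_0\le\delta_1$, and \eqref{diss} and \eqref{obsin} give
\[
E(u(n+1))\le(1-\beta_1^{-1})E(u(n)).
\]
Define $\kappa$ by $e^{-2\kappa}=1-\beta_1^{-1}$. As $E$ is nonincreasing, it
remains to show that $E(u(n_0))\le\eps_0$ for some $n_0$ depending only on $R$.

Choose $n_0$ with $(1-\beta_R^{-1})^{n_0}R\le\eps_0$. It suffices to know that
\eqref{obsin} applies to $u(0),\dots,u(n_0-1)$. Under (H) this is clear. In
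general, there is $\delta'>0$ such that $E(u_0)\le R$ and $\|u_0\|_0\le\delta'$
imply $\|u(t)\|_0\le\delta_R$ on $[0,n_0]$. For otherwise Lemma \ref{weak} would
produce a nonzero solution with zero initial value. \qed

\medskip\noindent{\bf Proof of Proposition \ref{obs}.}
If one of the two assertions is false, there are solutions $u_n$ with
$0<E(u_n(0))\le R$ and
\begin{equation}\label{contra}
\int_0^T\|G^*E'(u_n)\|_0^2\,dt<\frac1nE(u_n(0)),
\end{equation}
and either $\|u_n(0)\|_0\to0$ or (H) holds. After extraction,
$\alpha_n=\|u_n(0)\|_1$ converges to some $\alpha\ge0$.

\medskip\noindent\underline{(i) $\alpha>0$.}

\smallskip
Let $u$ be a limit given by Lemma \ref{weak}. If $\|u_n(0)\|_0\to0$, then
$u(0)=0$ and so $u=0$. Suppose that (H) holds. For each $t$, $G^*E'(u_n(t))$
converges weakly to $G^*E'(u(t))$. By \eqref{contra} and Fatou's lemma,
$aE'(u)=0$. Hence $K(u)=0$, so $\pt u+iE'(u)=0$, and $\pt u=0$ in
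$\omega\times(0,T)$. Corollary \ref{ucp} gives $u=0$ in this case too.

Thus $u_n\to0$ in $L^\infty L^2$. The sequence is bounded in $S([0,T])$ by
\eqref{Sb}. By \eqref{contra}, $G^*E'(u_n)\to0$ in $L^2L^2$, and so
$K(u_n)\to0$ in $L^2H^1$. Proposition \ref{compact} yields $\alpha_n\to0$, a
contradiction.

\medskip\noindent\underline{(ii) $\alpha=0$.}

\smallskip
Let $v_n=u_n/\alpha_n$. By \eqref{Sb}, \eqref{F1} and Sobolev's inequality,
\[
\|F(u_n)\|_{L^1H^1}+\|F(u_n)\|_{L^\infty H^{-1}}\le C\alpha_n^5 .
\]
Since $E(u_n(0))\le C\alpha_n^2$, \eqref{contra} shows that
$\alpha_n^{-1}G^*E'(u_n)\to0$ in $L^2L^2$. Therefore $G^*D^2v_n\to0$ in $L^2L^2$
and $\alpha_n^{-1}K(u_n)\to0$ in $L^2H^1$. By Duhamel's formula,
$v_n-W(t)v_n(0)\to0$ in $L^\infty H^1$. Hence $G^*W(t)D^2v_n(0)\to0$ in $L^2L^2$.
As $\|D^2v_n(0)\|_{-1}=1$, this contradicts Corollary \ref{freeobs}. \qed

\begin{rmrk}\label{equiv}\rm
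For any $\omega$, the decay asserted in Theorem \ref{main1} holds if and only if
zero is the only solution of $\pt u+iE'(u)=0$ on $[0,\infty)$ with $\pt u=0$ in
$\omega\times(0,\infty)$. The condition is necessary, because such a solution
solves \eqref{closed} and has constant energy. Conversely, assume the condition,
and suppose that for some $R$ no pair $(T,\beta)$ makes \eqref{obsin} true for
all $E(u_0)\le R$. Take $u_n$ satisfying \eqref{contra} with $T=n$. A diagonal
extraction gives a limit of the above type, which is therefore zero. Cases (i)
and (ii) on $[0,1]$ then give a contradiction. Decay follows from \eqref{obsin}
as before.
\end{rmrk}

\section{Exact controllability}

Only a local result near zero is still missing. It holds for every $\omega$.

\begin{prpstn}\label{local}
There is $\eps_1>0$ such that, if $\|u_0\|_1\le\eps_1$, some
$h\in C([0,1];H^1)$ vanishing outside $\omega$ produces a solution
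$u\in S([0,1])$ of \eqref{open} with $u(0)=u_0$ and $u(1)=0$.
\end{prpstn}

\begin{proof}
By Corollary \ref{freeobs} and the Lax-Milgram theorem,
\[
L=\int_0^1W(-s)GG^*W(s)\,ds
\]
is an isomorphism from $H^{-1}$ onto $H^1$. For $v\in S([0,1])$, set
\begin{align*}
\psi(v)&=-L^{-1}\Big(u_0-i\int_0^1W(-s)F(v(s))\,ds\Big),\\
\Gamma(v)(t)&=W(t)u_0+\int_0^tW(t-s)\big[GG^*W(s)\psi(v)-iF(v(s))\big]\,ds .
\end{align*}
Then $\Gamma(v)(0)=u_0$ and $\Gamma(v)(1)=0$. By \eqref{duh}--\eqref{F2},
\begin{align*}
\|\Gamma(v)\|_S&\le C\|u_0\|_1+C\|v\|_S^5,\\
\|\Gamma(v)-\Gamma(w)\|_S&\le C(\|v\|_S+\|w\|_S)^4\|v-w\|_S .
\end{align*}
For small $\eps_1$, $\Gamma$ is a contraction of the closed ball of radius
$2C\eps_1$. Its fixed point $u$ solves \eqref{open} with $h=GG^*W(t)\psi(u)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2} and end of the proof of Theorem
\ref{main4}.}
Let $u_0$ satisfy the assumptions of either theorem. By Theorem \ref{stab},
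there is $T_1=T_1(R)$ such that the solution of \eqref{closed} satisfies
$\|u(T_1)\|_1\le\eps_1$. The input $h=-K(u)$ is bounded in $H^1$ and vanishes
outside $\omega$. Follow it by the control of Proposition \ref{local}, and undo
the factor $e^{-it}$. This steers \eqref{forced} from $u_0$ to $0$ in time
$T_2=T_1+1$.

In the same way, some input $g$ gives a trajectory $w$ of \eqref{forced} from
$\bar u_1$ to $0$ in time $T_2$. Then $\bar w(2T_2-t)$ solves \eqref{forced} on
$[T_2,2T_2]$ with input $\bar g(2T_2-t)$, and goes from $0$ to $u_1$. Joining the
two trajectories gives the result with $T=2T_2$. \qed

\end{document}
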